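\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{mathrsfs,amsmath,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hi}{\mathcal H}
\newcommand{\A}{\mathcal A}

\title{Large $N$ Yang--Mills theory on the cylinder and the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the free energy of $\mathrm U(N)$ Yang--Mills theory on a cylinder has a large $N$ limit for arbitrary boundary spectral measures, given by the variational formula of Gross and Matytsin. This yields the large deviations of the spectral measure of the unitary Brownian motion. For a disc whose boundary measure is even and has a gap at $-1$, we solve the variational problem at every area, by constructing a quantity that is constant along the characteristics of the complex Burgers equation. We prove that a third order phase transition occurs at the area predicted by Gross and Matytsin, and we compute its coefficient.
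\end{abstract}
\maketitle

\section{Introduction}
Let $p_t$ be the heat kernel of $\mathrm U(N)$ with respect to the Haar probability measure, for the metric $|X|^2=N\operatorname{Tr}(X^*X)$ and the generator $\frac12\Delta$. The Yang--Mills partition function of a cylinder of area $t$, with boundary holonomies conjugate to $U$ and $V$, is
\[
Z_t(U,V)=\int_{\mathrm U(N)}p_t(U^{-1}WVW^{-1})\,dW .
\]
The disc corresponds to $U=I$ and the sphere to $U=V=I$. Consider a simple loop that cuts the cylinder into two cylinders of areas $s$ and $t-s$. The conjugacy class of its holonomy has density $Z_s(U,\cdot)Z_{t-s}(\cdot,V)/Z_t(U,V)$, see \cite{Lev}.

On the sphere, Douglas and Kazakov \cite{DK} found that $\lim N^{-2}\log Z_t$ has a third order transition at $t=\pi^2$. This case is now rigorously understood \cite{BS,DN,LM,LW}, because the character expansion of $Z_t(I,I)$ has positive terms. With boundary holonomies the terms oscillate. In 1995, Gross and Matytsin \cite{GM} predicted that the limit exists for all boundary spectral measures and is governed by the complex Burgers equation. They attributed the transition to the closing of a gap in the spectra of the holonomies, and they predicted the critical area of the disc. The flat analogue of the first prediction, Matytsin's formula \cite{Mat} for the Harish-Chandra--Itzykson--Zuber integral, was proved by Guionnet and Zeitouni \cite{GZ} and Guionnet \cite{Gui}. On the unitary group, Cabanal-Duvillard and Guionnet \cite{CDG} proved a large deviation upper bound for the Brownian motion, and Ueda \cite{Ued} recently gave a weak lower bound for its noncommutative distribution. Zelditch \cite{Zel} treated the case where one holonomy is a Coxeter element, and reported a disagreement with \cite{GM}. As far as we know, even the existence of the limit has remained open for general boundary conditions.

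We identify the unit circle with $\T=\R/2\pi\mathbb Z$. Let $\mathscr M$ be the set of probability measures on $\T$, with the quadratic Wasserstein distance $d$, and put
$\Sigma(\mu)=\iint\log|e^{ix}-e^{iy}|\,d\mu(x)d\mu(y)$.
A \emph{path} is a continuous curve $(\mu_s)_{0\le s\le t}$ in $\mathscr M$ with densities $\rho_s$ for a.e.\ $s$, together with a field $v\in L^2(\rho\,dx\,ds)$ such that $\partial_s\rho+\partial_x(\rho v)=0$ in distributions. Its action is
\[
\A(\rho,v)=\int_0^t\!\!\int_\T\Big(\frac12\rho v^2+\frac{\pi^2}{6}\rho^3\Big)dx\,ds .
\]
Our first result confirms the prediction for the cylinder.

\begin{teo}\label{cyl}
Let $t>0$, and suppose that the spectral measures of $U_N,V_N\in\mathrm U(N)$ converge to $\mu,\nu$.
\begin{enumerate}
\item $N^{-2}\log Z_t(U_N,V_N)$ converges to a limit $F_t(\mu,\nu)$, which is locally Lipschitz on $(0,\infty)\times\mathscr M^2$. On the dense set where $\Sigma(\mu)$ and $\Sigma(\nu)$ are finite,
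\begin{equation}\label{formula}
F_t(\mu,\nu)=\frac t{24}-\frac{\Sigma(\mu)+\Sigma(\nu)}2-\min\A(\rho,v),
\end{equation}
where the minimum is over paths from $\mu$ to $\nu$. The minimizing curve is unique.
\item The spectral measure at time $t$ of the unitary Brownian motion started at $U_N$ satisfies the large deviation principle with speed $N^2$ and rate function $-F_t(\mu,\cdot)-\Sigma$.
\item For $0<s<t$, the spectral measure of the holonomy at area $s$ converges in probability to a deterministic measure $\mu_s$. When \eqref{formula} applies, $(\mu_s)$ is the minimizing curve.
\end{enumerate}
\end{teo}

For the disc, let $\mu$ be an even probability measure on $[-a,a]$ with $a<\pi$, and set
\[
G(w)=\int\frac{d\mu(y)}{w-y},\qquad t_c=\frac{\pi}{G(\pi)},\qquad \kappa=\int\frac{d\mu(y)}{(\pi-y)^3},\qquad m_2=\int y^2d\mu(y),
\]
\[
F^0_t(\mu)=\frac t{24}+\frac34-\frac{\log t}2-\frac{m_2}{2t}+\frac12\iint\log\frac{(x-y)/2}{\sin((x-y)/2)}\,d\mu(x)d\mu(y).
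\]

\begin{teo}\label{disc}
Let $(\mu_s)$ be the measures of Theorem \ref{cyl}(3) for the boundary conditions $\delta_0,\mu$.
\begin{enumerate}
\item If $t\le t_c$, then $F_t(\delta_0,\mu)=F^0_t(\mu)$. If $t<t_c$, all the $\mu_s$ vanish on a common arc around $\pi$.
\item If $t>t_c$, then $\pi\in\operatorname{supp}\mu_s$ for some $s$. There are $h>0$ and an odd function $\Gamma(w)=\gamma(t)w^{-3}+O(w^{-5})$, bounded and holomorphic outside the segments $\pm\pi+i[-h,h]$, such that
\begin{equation}\label{defK}
K(w)=\frac wt-G(w)+\Gamma(w)
\end{equation}
has zero real part on these segments. Moreover,
\[
F_t(\delta_0,\mu)=F^0_t(\mu)-\int_{t_c}^t\frac{\gamma(u)}{2u^2}\,du .
\]
\item As $t\downarrow t_c$,
\[
F^0_t(\mu)-F_t(\delta_0,\mu)=\frac{\pi^3}{3\kappa\,t_c^6}(t-t_c)^3+O\big((t-t_c)^{7/2}\big).
\]
\end{enumerate}
\end{teo}
The value of $t_c$ is the one predicted in \cite{GM}. We know of no earlier form of the formulas in (2) and (3), except for $\mu=\delta_0$. The densities of the $\mu_s$ are given in Proposition \ref{flow}. For other boundary measures Theorem \ref{cyl} still applies, but we do not solve the variational problem.

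Our analysis of the disc parallels Hamdi's study of the free Jacobi process \cite{Ham}, which builds on \cite{Bia}. There the Herglotz transform solves a forced Burgers equation. A modified transform $K$ absorbs the forcing and is constant along the characteristics. These define conformal maps, and the density is read from the boundary values of $K$. Here the forcing is not given in advance, since it comes from the conditioning at the boundary. We use the forced equation to derive \eqref{formula}, following the smoothing argument of \cite{GZ}. We then show that \eqref{defK} is the conserved quantity on the disc. The new point is that above $t_c$ it lives on a slit domain.

Section 2 recalls facts on the Herglotz transform and the heat kernel, and Section 3 introduces the forced equation. Theorems \ref{cyl} and \ref{disc} are proved in Sections 4 and 5. Section 6 works out some examples.

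\section{Preliminaries}
\subsection{The Herglotz transform}
For $\mu\in\mathscr M$ and $|z|<1$, let
\[
H_\mu(z)=\int_\T\frac{e^{iy}+z}{e^{iy}-z}\,d\mu(y)=1+2\sum_{k\ge1}\hat\mu(k)z^k .
\]
We have $\Sigma(\mu)=-\sum_{k\ge1}|\hat\mu(k)|^2/k$, so $\Sigma$ is nonpositive and upper semicontinuous. The Poisson integral $\mu^r$, defined by $H_{\mu^r}(z)=H_\mu(rz)$, satisfies $\Sigma(\mu^r)\to\Sigma(\mu)$ as $r\uparrow1$. If $\mu$ has a smooth density $\rho$, then
\[
H_\mu(e^{ix})=2\pi\rho(x)+2i\Hi\rho(x),\qquad \Hi\rho(x)=\partial_x\int_\T\log|e^{ix}-e^{iy}|\rho(y)\,dy .
\]
The mean value property of $H_\mu^3$ gives $\int\rho(\Hi\rho)^2=\frac{\pi^2}3\int\rho^3-\frac1{12}$. Along a path with positive densities whose $x$-derivatives of all orders are bounded, $\frac d{ds}\Sigma(\mu_s)=2\int\rho v\Hi\rho$. For such a path we get
\begin{equation}\label{square}
\frac12\iint\rho\,(v\pm\Hi\rho)^2=\A(\rho,v)-\frac t{24}\pm\frac{\Sigma(\mu_t)-\Sigma(\mu_0)}2 .
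\end{equation}

\subsection{The heat kernel of the unitary group}
We regard class functions as symmetric functions of the eigenangles $\theta\in\T^N$, and write $\mu_\theta$ for the spectral measure. The Haar measure becomes
$\mathbb Q\propto\prod_{i\ne j}|e^{i\theta_i}-e^{i\theta_j}|\,d\theta$, and $\frac12\Delta$ becomes
\[
L=\frac1{2N}\sum_i\Big(\partial_i^2+\sum_{j\ne i}\cot\frac{\theta_i-\theta_j}2\,\partial_i\Big),\qquad
\int fLg\,d\mathbb Q=-\frac1{2N}\int\nabla f\cdot\nabla g\,d\mathbb Q .
\]
\begin{teo}[\cite{HP}]\label{HP}
Under $\mathbb Q$, the measure $\mu_\theta$ satisfies the large deviation principle with speed $N^2$ and rate function $-\Sigma$.
\end{teo}
\begin{teo}[\cite{LY,Hamilton}]\label{LY}
Let $u>0$ solve $\partial_tu=\frac12\Delta u$ for $t>0$ on a closed $n$-dimensional manifold with nonnegative Ricci curvature. For $t_1<t_2$,
\[
\log u_{t_1}(x)\le\log u_{t_2}(y)+\frac n2\log\frac{t_2}{t_1}+\frac{\operatorname{dist}(x,y)^2}{2(t_2-t_1)} .
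\]
If $u\le A$, then $t|\nabla\log u|^2\le2\log(A/u)$.
\end{teo}
Write $F^N_t=N^{-2}\log Z_t$.
\begin{lem}\label{lip}
For $t$ in a compact subset of $(0,\infty)$, there is $C$ independent of $N$ such that $|F^N_t|\le C$ and $F_t^N$ is $C$-Lipschitz for $d$ in each of the two spectral measures.
\end{lem}
\begin{proof}
The group has dimension $N^2$, diameter $\pi N$ and nonnegative Ricci curvature. Since $\min p_t\le1\le\max p_t$, the first inequality of Theorem \ref{LY} gives $|\log p_t|\le N^2(\frac12\log2+\pi^2/t)$. The second, applied from time $t/2$, gives $|\nabla\log p_t|\le CN$. Both bounds pass to $\log Z_t$. Finally, two conjugacy classes whose spectral measures are at distance $\delta$ contain diagonal matrices at distance at most $N\delta$.
\end{proof}

\section{Notations and the forced Burgers equation}
Let $\mu^N_s$ be the spectral measure of the Brownian motion started at $U_N$. For $\phi\in C^\infty([0,t]\times\T)$ and a continuous curve $\boldsymbol\mu=(\mu_s)$, put
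\[
\ell_\phi(\boldsymbol\mu)=\Big[\int\phi_s\,d\mu_s\Big]_0^t-\int_0^t\Big(\int\partial_s\phi\,d\mu_s+\frac14\iint(\phi_s'(x)-\phi_s'(y))\cot\frac{x-y}2\,d\mu_sd\mu_s\Big)ds,
\]
\[
\Lambda_\phi(\boldsymbol\mu)=\ell_\phi(\boldsymbol\mu)-\frac12\int_0^t\!\!\int(\phi_s')^2d\mu_s\,ds,\qquad \mathcal I=\sup_\phi\Lambda_\phi .
\]
We recall the upper bound of \cite{CDG}. Each $\Lambda_\phi$ is continuous, and It\^o's formula gives $\mathbb E\exp(N^2\Lambda_\phi(\boldsymbol\mu^N))=1$. The $k$-th Fourier coefficient of $\mu^N_s$ is the sum of a function that is Lipschitz uniformly in $N$ and a martingale whose bracket grows at rate at most $k^2/N^2$. Hence $\boldsymbol\mu^N$ is exponentially tight at speed $N^2$, and Chebyshev's inequality gives, for every closed set $\mathcal C$ of curves,
\begin{equation}\label{upperLDP}
\limsup N^{-2}\log\mathbb P(\boldsymbol\mu^N\in\mathcal C)\le-\inf_{\mathcal C}\mathcal I .
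\end{equation}

Suppose $\mathcal I(\boldsymbol\mu)<\infty$. The Riesz representation theorem gives a real function $b$ with
\[
\ell_\phi(\boldsymbol\mu)=\iint b\,\phi_s'\,d\mu_sds\quad\text{for all }\phi,\qquad \frac12\iint b^2d\mu_sds=\mathcal I(\boldsymbol\mu).
\]
In particular the Fourier coefficients are equicontinuous on the sublevel sets of $\mathcal I$, which are therefore compact. Take $\phi=e^{-iky}$ and sum over $k$. With $H=H_{\mu_s}(z)$, we obtain
\begin{equation}\label{pde}
\partial_sH+z\partial_z\Big(\frac{H^2}4+iB\Big)=0,\qquad B(s,z)=\int_\T\frac{e^{iy}+z}{e^{iy}-z}\,b(s,y)\,d\mu_s(y).
\end{equation}
For $b=0$ this is the equation of the free unitary Brownian motion.

\section{Analysis of the partition function of the cylinder}
In the next two propositions, $\Sigma(\mu)$ and $\Sigma(\nu)$ are finite, $F^N$ stands for $F^N_t(U_N,V_N)$, and
\[
\mathcal F(\rho,v)=\frac t{24}-\frac{\Sigma(\mu)+\Sigma(\nu)}2-\A(\rho,v).
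\]
The action is convex in $(\rho,\rho v)$, and strictly convex in $\rho$.

\begin{pro}\label{up}
There is a path from $\mu$ to $\nu$ such that $\limsup F^N\le\mathcal F(\rho,v)$.
\end{pro}
\begin{proof}
The conjugacy class at time $t$ has density $Z_t(U_N,\cdot)$ with respect to $\mathbb Q$. By Lemma \ref{lip} and Theorem \ref{HP},
\[
\limsup N^{-2}\log\mathbb P\big(d(\mu^N_t,\nu)\le\delta\big)\ge\limsup F^N-C\delta+\Sigma(\nu).
\]
Apply \eqref{upperLDP} to the curves whose ends are within $\delta$ of $\mu$ and $\nu$, and let $\delta\to0$. By compactness, we get a curve $\boldsymbol\mu$ from $\mu$ to $\nu$ with
\begin{equation}\label{Ibound}
\mathcal I(\boldsymbol\mu)\le-\limsup F^N-\Sigma(\nu).
\end{equation}

Restrict \eqref{pde} to the circle $z=re^{ix}$ and take real parts. With $2\pi\rho^r=\Re H$ and $2\pi j^r=\Re B$, this reads
\[
\partial_s\rho^r+\partial_x\big(\rho^r\Hi\rho^r+j^r\big)=0 .
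\]
So $\rho^r$ is a path from $\mu^r$ to $\nu^r$, with velocity $v^r=\Hi\rho^r+j^r/\rho^r$. The functions $\rho^r$ and $j^r$ are the Poisson integrals of $\mu_s$ and $b\mu_s$. The Cauchy--Schwarz inequality then gives $\frac12\iint(j^r)^2/\rho^r\le\mathcal I(\boldsymbol\mu)$, and by \eqref{square},
\[
\A(\rho^r,v^r)\le\mathcal I(\boldsymbol\mu)+\frac t{24}+\frac{\Sigma(\nu^r)-\Sigma(\mu^r)}2 .
\]
Hence $\rho^r$ is bounded in $L^3$ and $\rho^rv^r$ is bounded in $L^{3/2}$ as $r\uparrow1$. A weak limit point is a path from $\mu$ to $\nu$, and its action is at most $\liminf\A(\rho^r,v^r)$ by convexity. We conclude with \eqref{Ibound}.
\end{proof}

\begin{pro}\label{low}
Every path from $\mu$ to $\nu$ satisfies $\liminf F^N\ge\mathcal F(\rho,v)$.
\end{pro}
\begin{proof}
Suppose first that $\rho$ and $v$ are smooth and $\rho>0$. We transport the Haar measure along the path, by a change of variables of the kind used in \cite{Shc}. Let $X_0$ be a diffeomorphism of $\T$ that carries the uniform measure to $\mu$. Define $X_s$ by $\partial_sX_s=v_s\circ X_s$, and let $Y_s=X_s^{-1}$. The image $\mathbb Q_s$ of $\mathbb Q$ under $X_s^{\otimes N}$ has density $q_s$ with respect to $\mathbb Q$, where
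\[
\log q_s=\sum_{i,j}k_s(\theta_i,\theta_j),\qquad k_s(x,y)=\log\frac{|e^{iY_s(x)}-e^{iY_s(y)}|}{|e^{ix}-e^{iy}|},\qquad k_s(x,x)=\log Y_s'(x).
\]
The kernel $k_s$ is smooth, and $\int k_s(x,y)\rho_s(y)dy=-\int\log|e^{ix}-e^{iy}|\rho_s(y)dy$. Under $\mathbb Q_s$ the measure $\mu_\theta$ converges in probability to $\mu_s$. Therefore, in probability and boundedly,
\begin{equation}\label{lln}
N^{-2}\log q_s\to-\Sigma(\mu_s),\qquad \max_i\Big|\frac{\partial_i\log q_s}{2N}+\Hi\rho_s(\theta_i)\Big|\to0 .
\end{equation}

Let $u_s$ solve the heat equation with $u_0=q_0\exp(-CN^2d(\mu_\theta,\mu))$, where $C$ comes from Lemma \ref{lip}. We have $\partial_s\log u=L\log u+\frac1{2N}|\nabla\log u|^2$. Integrating by parts, we get
\begin{align*}
\frac d{ds}\int\log u_s\,d\mathbb Q_s
&=\sum_i\int\Big[\frac{(\partial_i\log u_s)^2}{2N}+\Big(v_s(\theta_i)-\frac{\partial_i\log q_s}{2N}\Big)\partial_i\log u_s\Big]d\mathbb Q_s\\
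&\ge-\frac N2\sum_i\int\Big(v_s(\theta_i)-\frac{\partial_i\log q_s}{2N}\Big)^2d\mathbb Q_s .
\end{align*}
By Lemma \ref{lip} and the choice of $u_0$, we have $u_t\le e^{o(N^2)}Z_t(U_N,\cdot)$. Hence $\int\log u_t\,d\mathbb Q_t\le N^2F^N+o(N^2)$. Integrating in $s$ and using \eqref{lln} and \eqref{square}, we find
\[
\liminf F^N\ge-\Sigma(\mu)-\frac12\iint\rho\,(v+\Hi\rho)^2=\mathcal F(\rho,v).
\]

For a general path, convolve $(\rho,\rho v)$ with the Poisson kernel in $x$ and with a mollifier in $s$. This gives a smooth positive path on $[\varepsilon,t-\varepsilon]$, which we stretch to $[0,t]$. By convexity its action is at most $(1+o(1))\A(\rho,v)$ as the regularization is removed. Its ends converge to $\mu$ and $\nu$. Lemma \ref{lip} and the upper semicontinuity of $\Sigma$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyl}]
The two propositions give \eqref{formula} and the existence of a minimizer. Its curve is unique by strict convexity. Lemma \ref{lip} extends the convergence to all $\mu,\nu$, makes it uniform, and shows that $F_t$ is Lipschitz in $(\mu,\nu)$.

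For the dependence on $t$, we may assume that the entropies are finite. Take the minimizer, and times $s_1\in(t/4,t/3)$ and $s_2\in(2t/3,3t/4)$ at which its density is in $L^3$. Apply \eqref{formula} to the two outer pieces. Since $\Sigma\le0$, the action of the middle piece is at most
\[
\frac t{24}+F_{s_1}(\mu,\mu_{s_1})+F_{t-s_2}(\mu_{s_2},\nu)-F_t(\mu,\nu),
\]
which is bounded locally uniformly in $t$. Stretching this piece in time gives $F_{t+\tau}\ge F_t-C|\tau|$ for $|\tau|\le t/6$. This proves (1).

Statement (2) follows from Theorem \ref{HP} and Varadhan's lemma. In the same way,
\begin{equation}\label{dpp}
F_t(\mu,\nu)=\max_{\lambda\in\mathscr M}\big\{F_s(\mu,\lambda)+\Sigma(\lambda)+F_{t-s}(\lambda,\nu)\big\},
\end{equation}
and the spectral measure of the holonomy concentrates on the maximizers.

We show that there is only one maximizer. For finite entropies, \eqref{formula} shows that $\lambda\mapsto F_s(\mu,\lambda)+\frac12\Sigma(\lambda)$ is concave. By continuity this holds for every $\mu$, and likewise in the other variable. Applying \eqref{dpp} twice more, we see that any maximizer $\lambda$ is the value at time $s$ of a path on $[s/2,(s+t)/2]$, with ends $\alpha,\beta$ of finite entropy, which maximizes
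\[
\Big(F_{s/2}(\mu,\alpha)+\frac{\Sigma(\alpha)}2\Big)+\Big(F_{(t-s)/2}(\beta,\nu)+\frac{\Sigma(\beta)}2\Big)-\A(\rho,v).
\]
This functional is concave, and strictly so in $\rho$. Hence $\lambda$ is unique.

Finally, suppose that \eqref{formula} applies. Splitting the minimizing path shows that its value at time $s$ attains the maximum in \eqref{dpp} for a.e.\ $s$. This extends to every $s$ by the continuity of $F$ and the upper semicontinuity of $\Sigma$.
\end{proof}

\section{Analysis of the spectral distributions on the disc}
Fix $\mu$ as in Theorem \ref{disc}. We look for a function $K$ that is constant along the lines $s\mapsto w-(t-s)K(w)$ and equals $v+i\pi\rho$ where they meet the real axis. By symmetry no mass should cross the point $\pi$, so the lines that reach $\pm\pi$ should be vertical. This explains the boundary condition in Theorem \ref{disc}.

For $t\le t_c$, we define $K$ by \eqref{defK} with $\Gamma=0$, $\gamma=0$, and we put $S=\emptyset$. For $t>t_c$, we let $S$ be the union of the segments $\pm\pi+i[-h,h]$. In both cases $D=\C^+\setminus S$.

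\subsection{The conserved quantity}
Let $\omega_h$ be the Green equilibrium measure of $\pi+i[-h,h]$ in the right half-plane. In the variable $y=\Im w$, it is the probability measure on $[-h,h]$ of least energy for the kernel $\frac12\log\big(1+4\pi^2/(y-y')^2\big)$. Its potential is constant on the segment, so Green's formula gives the following criterion.

\medskip
\noindent(P) \emph{Let $g$ be continuous on the Riemann sphere, harmonic off $S$, and odd under $w\mapsto-\bar w$. Then $g$ has a single-valued conjugate if and only if $\int g(\pi+iy)\,d\omega_h(y)=0$.}

\begin{lem}\label{exist}
For $t>t_c$, there are $h$ and $\Gamma$ as in Theorem \ref{disc}(2), with $\Gamma(\bar w)=\overline{\Gamma(w)}$. Moreover $h\to0$ as $t\downarrow t_c$.
\end{lem}
\begin{proof}
Put $\vartheta(h)=\int\Re G(\pi+iy)\,d\omega_h(y)$. For $y\ne0$ we have $0<\Re G(\pi+iy)<G(\pi)$, so $\vartheta(h)<G(\pi)$, and $\vartheta(h)\to G(\pi)$ as $h\to0$.

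After rescaling to $[-1,1]$, the kernel is $-\log|y-y'|$ plus a function continuous in $(h,y,y')$. By uniqueness of the minimizer, $\omega_h$ and $\vartheta(h)$ are continuous in $h$. The uniform measure on $[-h,h]$ has energy $O(1/h)$, and the kernel is positive and bounded below on bounded sets. So the $\omega_h$-mass of any bounded set tends to $0$ as $h\to\infty$, and $\vartheta(h)\to0$. Hence the equation
\[
\vartheta(h)=\pi/t
\]
has a solution for every $t>t_c$, and all its solutions tend to $0$ as $t\downarrow t_c$.

Solve the Dirichlet problem in the complement of $S$ with data $\Re(G(w)-w/t)$. The solution is even under $w\mapsto\bar w$ and odd under $w\mapsto-\bar w$. By (P) it is the real part of a holomorphic function $\Gamma$ with $\Gamma(\infty)=0$. This function is odd and commutes with conjugation.

Since $\Re K=0$ on $S$, Schwarz reflection continues $K$ across each side of $S$, and across the tips in a square root coordinate. In particular $\Gamma$ is bounded. Also $K$ vanishes at $\pm\pi$ from either side, being both real and imaginary there.

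For an integer $n\ge0$, integration over a large circle gives
\begin{equation}\label{moments}
\frac1{2\pi i}\oint K(w)\cos(nw)\,dw=-\int\cos(nx)\,d\mu(x).
\end{equation}
Indeed, both sides are real. Their difference comes from the integrals around $S$, where $K(w)\cos(nw)\,dw$ is real, so it is also purely imaginary. The case $n=0$ shows that $\Gamma$ has no term in $w^{-1}$.
\end{proof}

Formula \eqref{moments} clearly holds for $t\le t_c$ too. In all cases,
\begin{equation}\label{expansion}
K(w)=\frac wt-\frac1w+\frac{\gamma-m_2}{w^3}+O(w^{-5}).
\end{equation}

\begin{lem}\label{signs}
On $D$ and on both sides of $S\cap\C^+$, we have
\[
\Im K(w)>\frac{\Im w}t,\qquad \Im\frac{K(w)}{w-\pi}\le0 .
\]
\end{lem}
\begin{proof}
The harmonic function $\Im(K-w/t)=\Im(\Gamma-G)$ tends to $0$ at infinity, has nonnegative lower limits on $\R$, and is not constant. Since $\Re(K-w/t)$ is constant on each segment, it continues by even reflection across $S\cap\C^+$, including the tips. So it has no minimum there or in $D$, and the first inequality follows.

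For the second, write
\begin{equation}\label{quot}
\frac{K(w)}{w-\pi}=\int\frac{d\mu(y)}{(\pi-y)(w-y)}+\frac{w/t+\Gamma(w)-G(\pi)}{w-\pi}.
\end{equation}
The integral has negative imaginary part. If $t\le t_c$, the last term equals $\frac1t+\frac{\pi/t-G(\pi)}{w-\pi}$ with $\pi/t-G(\pi)\ge0$, and we are done.

Let $t>t_c$. By \eqref{quot}, the imaginary part has nonpositive upper limits on $\R\setminus\{\pm\pi\}$. It tends to $0$ at infinity and on the right segment, including the point $\pi$, where $K$ vanishes. On the left segment it equals $\Im K\cdot\Re\frac1{w-\pi}\le0$. The maximum principle concludes.
\end{proof}

\subsection{The characteristics}
Put $\Phi_s(w)=w-(t-s)K(w)$ and $\Omega_s=\{w\in D:\Phi_s(w)\in D\}$.

\begin{pro}\label{flow}
For $0<s<t$, the map $\Phi_s$ is conformal from $\Omega_s$ onto $D$. Let $K_s=K\circ\Phi_s^{-1}$, and write $K_s(x+i0)=v_s(x)+i\pi\rho_s(x)$ for its boundary values. Then:
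\begin{enumerate}
\item $\rho_s$ is an even probability density on $[-\pi,\pi]$, and $v_s$ is odd. Both are bounded there, locally uniformly in $s\in(0,t)$.
\item $(\rho,v)$ is a path on $\T$ over every compact subinterval of $(0,t)$. It tends to $\delta_0$ as $s\to0$ and to $\mu$ as $s\to t$.
\item For every $s$,
\[
\int\Big(\frac12\rho_sv_s^2-\frac{\pi^2}6\rho_s^3\Big)dx=E:=-\frac1{2t}+\frac{m_2-\gamma}{2t^2}.
\]
\end{enumerate}
\end{pro}
\begin{proof}
By Lemma \ref{signs}, $\Im\Phi_s(w)<\Im w$. On $S$ we have $\Re\Phi_s=\pm\pi$, and at infinity $\Phi_s(w)=\frac stw+O(1/w)$. It follows that $\Phi_s:\Omega_s\to D$ is proper. Since $D$ is connected, all its points have the same number of preimages, counted with multiplicity. A point with large imaginary part has exactly one, so $\Phi_s$ is conformal.

As $K$ is constant along $s\mapsto\Phi_s(w)$, we have
\begin{equation}\label{burgers}
\partial_sK_s+K_s\partial_zK_s=0,\qquad K_s(z)=\frac{\Phi_s^{-1}(z)-z}{t-s}.
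\end{equation}
The second formula shows that $K_s$ is bounded on bounded sets, locally uniformly in $s$. So it has boundary values almost everywhere. The parities follow from $K_s(-\bar z)=-\overline{K_s(z)}$.

For $z=\Phi_s(w)$, Lemma \ref{signs} gives
\begin{equation}\label{wall}
\Im\big(K(w)\,\overline{(z-\pi)}\big)=\Im\big(K(w)\,\overline{(w-\pi)}\big)\le0 .
\end{equation}
Hence $\rho_s=0$ on $(\pi,\infty)$, and by symmetry outside $[-\pi,\pi]$.

Let $z_0\in S\cap\C^+$. If $z_0=\Phi_s(w_0)$ for some $w_0\in D$, then $\Phi_s$ is injective near $w_0$, because points of $D$ have a single preimage. In that case $K_s$ continues holomorphically across $z_0$. Otherwise $\Phi_s^{-1}(z)$ approaches $S$ as $z\to z_0$, and so $\Re K_s(z)\to0$.

Now let $Q(z,\zeta)$ be one of $\zeta\cos nz$, $\zeta^2\sin nz$ and $\zeta^3$. Each is purely imaginary when $\Re z=\pm\pi$ and $\Re\zeta=0$. In both of the above cases, the two sides of $S$ together contribute nothing to $\Im\int Q(z,K_s)\,dz$. Near infinity, $K_s$ is meromorphic and real on $\R$. Cauchy's theorem in $D$ and the substitution $z=\Phi_s(w)$ give
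\begin{equation}\label{contour}
\int_{-\pi}^\pi\Im Q\big(x,K_s(x+i0)\big)\,dx=-\frac1{2i}\oint Q(\Phi_s,K)\,d\Phi_s ,
\end{equation}
where the contour is a fixed large circle in the $w$-plane.

For $Q=\zeta$ and $Q=\zeta^3$ we may replace $d\Phi_s$ by $dw$, since the difference is an exact form. Then \eqref{expansion} gives $\int\rho_s=1$ and statement (3).

For $Q=\zeta\cos nz$, the right side of \eqref{contour} is smooth in $s\in[0,t]$. At $s=t$ it equals $\pi\int\cos(nx)\,d\mu$ by \eqref{moments}. At $s=0$ it equals $\pi$, because $\Phi_0=t/w+O(w^{-3})$. This gives the two limits in (2). Finally, $\partial_s\Phi_s=K$ and integration by parts give
\[
\frac d{ds}\oint K\cos(n\Phi_s)\,d\Phi_s=-\frac n2\oint K^2\sin(n\Phi_s)\,d\Phi_s .
\]
By \eqref{contour}, this says $\frac d{ds}\int\rho_s\cos nx=-n\int\rho_sv_s\sin nx$. The equations for the test functions $\sin nx$ hold by parity. So $(\rho,v)$ solves the continuity equation on $\T$.
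\end{proof}

\begin{pro}\label{optimal}
For $0<\varepsilon<t/2$, the path $(\rho,v)$ on $[\varepsilon,t-\varepsilon]$ minimizes the action among all paths on $\T$ with the same ends.
\end{pro}
\begin{proof}
We use the duality argument of optimal transport \cite{BB}. By \eqref{burgers}, the form $K_s\,dz-\frac12K_s^2\,ds$ is closed for $0<s<t$, $|\Re z|<\pi$, $\Im z>0$. The real part of a primitive has a Lipschitz trace $\phi$ on $[\varepsilon,t-\varepsilon]\times[-\pi,\pi]$, and almost everywhere
\[
\partial_x\phi=v,\qquad \partial_s\phi=\tfrac12(\pi^2\rho^2-v^2).
\]
Since $v$ is odd, $\phi$ is a Lipschitz function on $[\varepsilon,t-\varepsilon]\times\T$.

Let $(\tilde\rho,\tilde v)$ be a path with the same ends. As $\tilde\rho$ and $\tilde\rho\tilde v$ are integrable functions, $\phi$ is an admissible test function. Young's inequality gives
\[
\Big[\int\phi_s\rho_s\Big]_\varepsilon^{t-\varepsilon}=\iint\tilde\rho\Big(\frac{\pi^2\rho^2-v^2}2+v\tilde v\Big)\le\A(\tilde\rho,\tilde v)+\frac{\pi^2}3\iint\rho^3 ,
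\]
with equality for $(\tilde\rho,\tilde v)=(\rho,v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Write $F_t=F_t(\delta_0,\mu)$, and let $\A_\varepsilon$ be the action of $(\rho,v)$ on $[\varepsilon,t-\varepsilon]$. By Theorem \ref{cyl} and Propositions \ref{flow} and \ref{optimal},
\begin{equation}\label{limit}
F_t=\lim_{\varepsilon\to0}F_{t-2\varepsilon}(\rho_\varepsilon,\rho_{t-\varepsilon})
=\frac t{24}-\lim_{\varepsilon\to0}\Big(\A_\varepsilon+\frac{\Sigma(\rho_\varepsilon)+\Sigma(\rho_{t-\varepsilon})}2\Big).
\end{equation}
Moreover, $\rho_s$ attains the maximum in \eqref{dpp} for the ends $\rho_\varepsilon,\rho_{t-\varepsilon}$, and hence in the limit for $\delta_0,\mu$. So $\mu_s=\rho_s\,dx$.

\emph{Proof of (1).} Here $\Phi_s(w)=\frac stw+(t-s)G(w)$, and $z/s-K_s(z)=\frac tsG(w)$ for $z=\Phi_s(w)$. These are Biane's equations \cite{Bia} for the Cauchy transform of
\[
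\frac stX+\sqrt{s(t-s)/t}\;Y,
\]
where $X$ has law $\mu$ and $Y$ is a standard semicircular variable free from $X$. So $\mu_s$ is the law of this variable, and $v_s=x/s-\Hi_\R\rho_s$, where $\Hi_\R$ is convolution with $\mathrm{p.v.}\,1/x$ on the line.

Let $M_s=\int x^2\rho_s=s^2m_2/t^2+s(t-s)/t$ and $\Sigma_\R(\rho)=\iint\log|x-y|\rho(x)\rho(y)\,dx\,dy$. Put
\[
\Psi_s=\frac{M_s}{2s}-\frac12\Sigma_\R(\rho_s)+\frac12\log s .
\]
Mollifying in $x$ and using the $L^2$ boundedness of $\Hi_\R$, we get $\frac d{ds}\Sigma_\R(\rho_s)=2\int\rho v\Hi_\R\rho$. Therefore
\[
\frac{d\Psi_s}{ds}=\int\rho_sv_s^2-\frac{M_s}{2s^2}+\frac1{2s}=\int\rho_sv_s^2-E=\int\Big(\frac12\rho_sv_s^2+\frac{\pi^2}6\rho_s^3\Big),
\]
and $\A_\varepsilon=\Psi_{t-\varepsilon}-\Psi_\varepsilon$.

Dilated by $\varepsilon^{-1/2}$, the measures $\mu_\varepsilon$ converge to the standard semicircle law, with uniformly bounded supports and densities \cite{Bia}. So $\Sigma_\R(\rho_\varepsilon)$ and $\Sigma(\rho_\varepsilon)$ both equal $\frac12\log\varepsilon-\frac14+o(1)$, and $\Psi_\varepsilon-\frac12\Sigma(\rho_\varepsilon)\to\frac34$. At the other end, the supports stay in a compact subset of $(-\pi,\pi)$, on which $\Sigma_\R-\Sigma$ has a continuous kernel. Thus \eqref{limit} gives $F_t=F_t^0(\mu)$.

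If $t<t_c$, there is $x_0\in(a,\pi)$ with $x_0/t\ge G(x_0)$. Then \eqref{quot} and \eqref{wall} hold with $x_0$ in place of $\pi$, and every $\mu_s$ is supported in $[-x_0,x_0]$.

\emph{Proof of (2).} Stretch the piece $[t/3,2t/3]$ of the path by the factor $\lambda=1+3\tau/t$. The kinetic part of its action is divided by $\lambda$ and the other part is multiplied by $\lambda$. By Proposition \ref{flow}(3), the action changes by $-\tau E+O(\tau^2)$, independently of $\varepsilon$. Letting $\varepsilon\to0$ in \eqref{formula} and using \eqref{limit}, we get, for $\tau$ of either sign,
\[
F_{t+\tau}\ge F_t+\tau\Big(\frac1{24}+E\Big)+O(\tau^2).
\]
Wherever $F_t$ is differentiable, its derivative is therefore $\frac1{24}+E=\partial_tF_t^0-\gamma/(2t^2)$. Since $F_t$ is locally Lipschitz, the integral formula follows from (1).

Next take $w_0$ on one side of the right segment, with $0<\Im w_0<h$. By Lemma \ref{signs}, the time $s=t-\Im w_0/\Im K(w_0)$ lies in $(0,t)$, and $\Phi_s(w_0)=\pi$. The continuation of $\Phi_s$ near $w_0$ is an open map that commutes with the reflection in the line $\Re w=\pi$. So for small $y>0$, one of the points $\pi\pm y$ equals $\Phi_s(w)$ for some $w\in D$ near $w_0$. The point $\pi+y$ is excluded by \eqref{wall}. Since $\Phi_s$ is open at $w$, we get $\pi\rho_s(\pi-y)=\Im K(w)>0$. Hence $\pi\in\operatorname{supp}\mu_s$.

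\emph{Proof of (3).} Let $\delta=G(\pi)-\pi/t=\pi(t-t_c)/(tt_c)$. As $h\to0$, we have on the right segment
\[
\Re\Gamma(\pi+iy)=\delta-\kappa y^2+O(h^4).
\]
Let $J(\zeta)=(\sqrt{\zeta^2+h^2}-\zeta)/h$, with the cut $i[-h,h]$ and $J(\zeta)\sim h/(2\zeta)$ at infinity. On the cut, $\Re J(iy)^2=1-2y^2/h^2$. Put
\[
\Gamma_0(w)=\frac{\kappa h^2}2\big(J(w-\pi)^2-J(w+\pi)^2\big)=\frac{\pi\kappa h^4}{2w^3}+O(w^{-5}).
\]
The function $R=\Gamma-\Gamma_0$ is single-valued, and $\Re R=\delta-\kappa h^2/2+O(h^4)$ on the right segment. By (P),
\[
\delta=\kappa h^2/2+O(h^4).
\]
The maximum principle then gives $\Re R=O(h^4)$ everywhere. So $R'=O(h^3)$ on the circles $|w\mp\pi|=2h$, and the coefficient of $w^{-3}$ in $R$ is
\[
-\frac1{6\pi i}\sum_\pm\oint_{|w\mp\pi|=2h}(w^3\mp\pi^3)R'(w)\,dw=O(h^5).
\]
We conclude that $\gamma=\pi\kappa h^4/2+O(h^5)=2\pi\delta^2/\kappa+O(\delta^{5/2})$. Inserting this in (2) gives (3).
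\end{proof}

\section{Special cases}
\subsection{The sphere}
For $\mu=\delta_0$ we have $t_c=\pi^2$ and $\kappa=\pi^{-3}$. Then $F_t=\frac t{24}+\frac34-\frac12\log t$ for $t\le\pi^2$, and the correction just above $\pi^2$ is asymptotic to $-(t-\pi^2)^3/(3\pi^6)$. This recovers the transition of Douglas and Kazakov \cite{DK}.

\subsection{Two conjugate eigenvalues}
For $\mu=\frac12(\delta_\theta+\delta_{-\theta})$ with $0<\theta<\pi$, we find $t_c=\pi^2-\theta^2$ and
\[
F_t^0(\mu)-F_t(\delta_0,\mu)\sim\frac{\pi^2\,(t-t_c)^3}{3(\pi^2+3\theta^2)(\pi^2-\theta^2)^3},\qquad t\downarrow t_c .
\]

\subsection{Semicircular boundary measure}
If $\mu$ is the centered semicircle law of variance $\sigma<\pi^2/4$, then $t_c=\frac\pi2\big(\pi+\sqrt{\pi^2-4\sigma}\big)$. On the critical sphere, a loop enclosing area $s>\pi^2/2$ has such a law, with $\sigma=s(\pi^2-s)/\pi^2$. The formula gives $t_c=s$, so the larger of the two discs bounded by the loop is itself critical.

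\end{document}
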